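\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jtau}{\langle\tau\rangle}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\by}{\mathbf y}
\newcommand{\bR}{\mathbf R}
\newcommand{\be}{\boldsymbol\eta}
\newcommand{\bP}{\boldsymbol\Phi}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\sS}{\mathscr S}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ep}{\epsilon}
\newcommand{\ls}{\lesssim}

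\title[Fermi's Golden Rule at All Frequencies]{Fermi's Golden Rule at All Frequencies: Exact Decay Laws and $H^1$ Scattering for Klein--Gordon Metastable States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study small solutions of the cubic Klein--Gordon equation in $\R^3$ with one bound state, of arbitrary frequency $\Omega\in(0,m)$. Under a nondegeneracy condition we prove scattering in the energy space. For weakly localized data, the amplitude of the bound state either is asymptotic to $(\kappa\gamma t)^{-1/\kappa}$, with explicit $\kappa$ and $\gamma$, or decays strictly faster. For slightly more localized data, the second case occurs exactly on an analytic manifold of codimension two. The results include the threshold frequencies $\Omega=m/3,m/5,\dots$, which were open. There the rate depends on the sign of the nonlinearity: for $\Omega=m/3$ it is $t^{-1/5}$ in the defocusing case and $t^{-1/8}$ in the focusing case. Away from thresholds, the golden rule is allowed to fail to any finite order. We show that the nondegeneracy condition is generic, and that it is necessary for the uniform decay estimate.
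\end{abstract}

\maketitle

\section{Introduction and Statement of Main Results}

A bound state of a linear equation can lose its energy very slowly once a nonlinearity couples it to the continuous spectrum. The resulting long-lived state is called metastable. This paper determines the law by which it decays.

\subsection{Physical Motivation}
Fermi's golden rule gives a transition rate as the square of a matrix element times a density of final states. In a nonlinear wave equation, the final states are reached through the harmonics of the bound state. The rule is inconclusive in two situations. The matrix element may vanish. Or a harmonic may fall on the edge of the continuum, where the density of states vanishes. In the second situation the outcome should depend on whether the nonlinear frequency shift pushes that harmonic into the continuum or out of it.

\subsection{Mathematical Motivation}
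We consider real solutions of
\begin{equation}\label{eq}
\partial_t^2u-\Delta u+V(x)u+m^2u=\lambda u^3,\qquad x\in\R^3,\quad\lambda\in\R\setminus\{0\},
\end{equation}
under the following standing assumptions.
\begin{itemize}
\item[(V1)] $V$ is real and $|\partial^\alpha V|\le C\jx^{-\delta}$ for $|\alpha|\le2$, with $\delta>5$.
\item[(V2)] Zero is neither an eigenvalue nor a resonance of $H=-\Delta+V$.
\item[(V3)] $B^2=H+m^2$ has exactly one eigenvalue $\Omega^2$, with $0<\Omega<m$.
\end{itemize}
Let $\psi$ be the real normalized eigenfunction, $P_d=\langle\cdot,\psi\rangle\psi$ and $P_c=1-P_d$. Write $\bu=(u,\partial_tu)$, and define the amplitude and phase of the bound state by
\[
2\rho(t)e^{i\theta(t)}=\langle u,\psi\rangle-i\Omega^{-1}\langle\partial_tu,\psi\rangle,
\qquad\text{so that}\quad u=2\rho\cos\theta\,\psi+P_cu.
\]
Let $\mathcal W=(W^{2,2}\cap W^{2,1})\times(W^{1,2}\cap W^{1,1})$.

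Following Sigal \cite{Si}, Soffer and Weinstein \cite{SW} proved $\rho\ls t^{-1/4}$ for small data in $\mathcal W$, when $3\Omega>m$ and the golden rule coefficient is nonzero. In the same setting, An and Soffer \cite{AS} gave a matching lower bound and proved $H^1$ scattering. The strongest decay result for one eigenvalue is the following.

\begin{theorem}[Lei, Liu and Yang \cite{LLY}]\label{old}
Let $(2N-1)\Omega<m<(2N+1)\Omega$. Assume that the golden rule coefficient of order $2N+1$ is nonzero, and that $V$ satisfies the commutator condition of \cite{SW}. If $\bu(0)$ is small in $\mathcal W$ and $\|P_c\bu(0)\|_{\mathcal W}\le C_0\rho(0)$, then
$\rho(t)\approx\rho(0)(1+\rho(0)^{4N}t)^{-1/(4N)}$.
\end{theorem}

Several eigenvalues are treated in \cite{LLY2}. Bambusi and Cuccagna \cite{BC} proved scattering in the energy space, without rates, for nonlinearities satisfying a generic condition. For quadratic nonlinearities and lower dimensions see \cite{LP,CDKP,Fa}.

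All these works assume that the golden rule holds at the first possible order, and all exclude the threshold case. The case $m=(2N+1)\Omega$ is stated as unsolved in \cite[\S1.3]{LLY}. For linear problems, thresholds and vanishing coefficients are studied in \cite{JN,CJN}. For nonlinear Schr\"odinger equations, the sign of the first nonvanishing coefficient is discussed in \cite{Ga}.

\subsection{Main Results}
Let $W$ be a wave operator of $H$, and let $\widetilde f=\widehat{W^*f}$ be the distorted Fourier transform, normalized to be unitary on $P_cL^2$. Let $\sS$ be the algebra of real $f$ with $\jx^af\in H^2$ for all $a$. For $f\in\sS$ and $\nu\ge m$ set
\[
I(f,\nu)=\int_{S^2}\big|\widetilde f\big(\sqrt{\nu^2-m^2}\,\mathbf n\big)\big|^2\,d\mathbf n .
\]
We look for a formal periodic solution of \eqref{eq},
\[
\sum_{d\ge1}\sum_{|j|\le d}r^de^{ij\omega t}\phi_{j,d}(x),\qquad\omega^2=\Omega^2+\sum_{l\ge1}c_lr^{2l},
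\]
with $j,d$ odd, $\phi_{-j,d}=\phi_{j,d}$, $\phi_{1,1}=\psi$, and $\phi_{1,d}\perp\psi$ for $d>1$. The equations are
\begin{equation}\label{rec}
(B^2-j^2\Omega^2)\phi_{j,d}=S_{j,d}:=\lambda\sum_{\substack{j_1+j_2+j_3=j\\ d_1+d_2+d_3=d}}\phi_{j_1,d_1}\phi_{j_2,d_2}\phi_{j_3,d_3}+j^2\sum_{l\ge1}c_l\phi_{j,d-2l}.
\end{equation}
The condition $S_{1,d}\perp\psi$ determines $c_{(d-1)/2}$. In particular $c_1=-3\lambda\|\psi\|_4^4$. Equation \eqref{rec} is solvable in $\sS$ if $0<j\Omega<m$. If $j\Omega>m$, it is solvable in $\sS$ exactly when $I(S_{j,d},j\Omega)=0$ (Lemma \ref{solv}). We define an odd integer $k$ in three cases.
\begin{itemize}
\item[(R)] \emph{$m/\Omega$ is not an odd integer.} Let $k$ be the first order $d$ at which \eqref{rec} is not solvable in $\sS$. Put $k=\infty$ if there is none.
\item[(D)] \emph{$m=n\Omega$ with $n$ odd, and $\lambda<0$.} Let $k=n$.
\item[(F)] \emph{$m=n\Omega$ with $n$ odd, and $\lambda>0$.} Let $k=n+2$, and take for $\phi_{n,n}$ the solution $H^{-1}S_{n,n}$ that vanishes at infinity.
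\end{itemize}
Put $\iota=1$ in case (D) and $\iota=0$ otherwise. For $k<\infty$ define
\[
\kappa=2k-2+\iota,\qquad s_*=\frac{2+\iota}{2\kappa},
\]
\begin{equation}\label{gamma}
\gamma=\begin{cases}
\displaystyle\frac{\pi}{4\Omega}\sum_{m/\Omega<j\le k}j\sqrt{j^2\Omega^2-m^2}\;I(S_{j,k},j\Omega)&\text{in cases (R) and (F)},\\[4mm]
\displaystyle\frac{\pi}{4\Omega}\,k^2\sqrt{c_1}\;I(S_{k,k},m)&\text{in case (D)}.
\end{cases}
\end{equation}
Our nondegeneracy condition is
\begin{equation}\tag{FGR}\label{FGR}
k<\infty\quad\text{and}\quad\gamma>0.
\end{equation}
In case (R) it says only that there is no localized formal periodic solution to all orders.

Let $\cH=H^1\times L^2$, with $\|\bv\|_\cH^2=\|Bv_1\|_2^2+\|v_2\|_2^2$, and let $A\bv=(v_2,-B^2v_1)$. We measure localization in the sum spaces
\[
\cD_s=\jx^{-s}\cH+\mathcal W,\qquad s\ge0.
\]
We write $f\sim g$ if $f/g\to1$ as $t\to+\infty$.

\begin{theorem}[Forward $H^1$ Scattering]\label{T1}
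Assume \eqref{FGR}. If $\|\bu(0)\|_\cH$ is sufficiently small, there is $\bu_+\in P_c\cH$ such that $\|\bu(t)-e^{tA}\bu_+\|_\cH\to0$ as $t\to+\infty$.
\end{theorem}

\begin{theorem}[Exact Decay Law]\label{T2}
Assume \eqref{FGR}, and let $s_*\le s\le\frac13$. If $\|\bu(0)\|_{\cD_s}$ is sufficiently small, then
\begin{equation}\label{unif}
\rho(t)\le C\jt^{-1/\kappa}\qquad(t\ge0),
\end{equation}
with $C$ independent of the data. Moreover, exactly one of the following holds.
\begin{itemize}
\item[(i)] The solution is metastable:
\[
\rho(t)\sim(\kappa\gamma t)^{-1/\kappa},\qquad
\theta(t)-\Omega t\sim\frac{c_1}{2\Omega}\frac{\kappa}{\kappa-2}\,t\rho(t)^2,\qquad
\|\bu(t)-e^{tA}\bu_+\|_\cH\sim2\sqrt2\,\Omega\rho(t).
\]
\item[(ii)] The amplitude decays faster: $\rho(t)\le C\jt^{-9s/5}$.
\end{itemize}
\end{theorem}

\begin{theorem}[Exceptional Data]\label{T3}
Assume \eqref{FGR}. There is a real analytic map $h$ from a neighborhood of $0$ in $P_c\cD_{1/3}$ to the plane $P_d\cH$, with $\|h(\mathbf f)\|_\cH\ls\|\mathbf f\|_{\cD_{1/3}}^3$, which has the following property. For small data in $\cD_{1/3}$, alternative {\rm(ii)} holds if and only if $P_d\bu(0)=h(P_c\bu(0))$.
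\end{theorem}

\begin{theorem}[On the Hypotheses]\label{T4}\leavevmode
\begin{itemize}
\item[(a)] If $0\le s<1/\kappa$, then \eqref{unif} does not hold uniformly on any neighborhood of $0$ in $\cD_s$. Hence the weight $s_*$ is optimal in cases {\rm(R)} and {\rm(F)}.
\item[(b)] If $\gamma=0$, then \eqref{unif} does not hold uniformly on any neighborhood of $0$ in $\cD_{1/3}$. If $k=\infty$, the same is true of every bound $\rho\le C\jt^{-a}$ with $a>0$.
\item[(c)] Let $V\in C_c^2$ be negative somewhere. Let $(\beta_0,\beta_1)$ be the interval of $\beta>0$ for which $-\Delta+\beta V$ satisfies {\rm(V2)} and has exactly one eigenvalue. Fix $\lambda$ and the ratio $\Omega/m\in(0,1)$; this determines $m$ as a function of $\beta$. Then \eqref{FGR} holds for all $\beta$ outside a discrete subset of $(\beta_0,\beta_1)$. In case {\rm(R)}, outside such a set $k$ is the least odd integer with $k\Omega>m$.
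\end{itemize}
\end{theorem}

\begin{remark}
At the threshold $m=n\Omega$ the rate is $t^{-1/(2n-1)}$ for $\lambda<0$ and $t^{-1/(2n+2)}$ for $\lambda>0$. In the setting of \cite{SW,AS} we have $k=3$ and $s_*=1/4$. There $\kappa\gamma$ is the constant $3\lambda^2\Gamma/\Omega$ of \cite{AS}.
\end{remark}

\begin{remark}
For small data in $\cD_{1/3}\supset\mathcal W$, alternative (i) holds whenever $\rho(0)>C\|P_c\bu(0)\|_{\cD_{1/3}}^3$. This contains the region of Theorem \ref{old}. Tsai and Yau \cite{TY} observed, for Schr\"odinger equations, that faster solutions exist, and \cite{LLY} points this out for \eqref{eq}. In particular, the condition $\langle u(0),\psi\rangle\neq0$ used in \cite{AS} does not by itself give a lower bound; see Remark \ref{counter}.
\end{remark}

\subsection{On Soliton Resolution Conjecture}
For small solutions of \eqref{eq}, the conjecture would say that only free waves survive. Theorem \ref{T1} proves this under \eqref{FGR}. We do not decide it when $k=\infty$, or when $\gamma=0$ at a threshold, and we do not know whether $k=\infty$ occurs. By Theorem \ref{T4}(b), the decay estimate \eqref{unif} cannot be extended to these cases. In case (D) we do not claim that the weight $s_*=3/(2\kappa)$ is optimal.

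\subsection{Main Difficulties}
\subsubsection{Question 1: how is the damping computed at a threshold?}
The usual argument integrates by parts in time and produces $(B-k\Omega)^{-1}$ and its powers, which are singular in case (D). We instead compare the memory term directly with the response at the instantaneous frequency $\omega(\rho)$. This uses only the $t^{-3/2}$ decay of a scalar kernel. In case (F) the $n$-th harmonic is trapped, with a tail of length $1/\rho$. We build this tail into a parametrix by leaving one resolvent unexpanded. The use of a parametrix with a symplectically orthogonal residual is taken from the refined profiles of \cite{CM,CMS}.

\subsubsection{Question 2: how are rates obtained from rough data?}
For our data the radiation decays locally only in an $L^2_t$ sense. We bound every memory term pointwise by a maximal function, and we close the argument in time-weighted $L^2$ norms. The unweighted case then serves for Theorem \ref{T1}. As in \cite{SW,AS}, we separate the wave driven by the bound state from the rest of the radiation. As in \cite{AS}, we prove that this wave scatters by differentiating its norm.

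\section{Background}

\subsection{Setup}
Throughout, $\ep$ is a small upper bound for the norm of the data, and $c>0$ is a small exponent that may change from line to line. Norms in time are taken over $[0,T]$, with constants independent of $T$. In case (R) we allow $k$ to be any odd integer $\ge3$ up to the order of the first obstruction. So $\gamma\ge0$, and \eqref{FGR} is used only where stated. With $p=k+\iota$ we have
\begin{equation}\label{expo}
\frac p\kappa=\frac12+s_*\le\frac45,\qquad\frac{k-2}\kappa=\frac12-s_*,\qquad\frac1\kappa\le s_*\le\frac3{10}.
\end{equation}

Write \eqref{eq} as $\dot\bu=X(\bu)$. The energy $E=\frac12\|\bu\|_\cH^2-\frac\lambda4\int u^4$ satisfies $dE=\Sigma(X,\cdot)$, where $\Sigma(\bv,\bv')=\langle v_1,v_2'\rangle-\langle v_2,v_1'\rangle$. Since $E$ is conserved, small solutions are global and $\|\bu(t)\|_\cH\ls\ep$.

Let $B_0=(m^2-\Delta)^{1/2}$ and $\mathsf v=v_1+iB_0^{-1}v_2$. In this variable the flow with $V=0$ is $e^{-itB_0}$. Fix $\sigma=7/5$ and set
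\[
|\bv|_-=\|\jx^{-\sigma}\mathsf v\|_2,\qquad|\bv|_6=\|\mathsf v\|_6,\qquad\|\bv\|_+=\|\jx^\sigma\bv\|_\cH .
\]
Then $|\bv|_-\ls|\bv|_6\ls\|\bv\|_\cH$ and $|\Sigma(\bv,\bv')|\ls|\bv|_-\|\bv'\|_+$.

For $f$ vanishing at negative times, let
\[
Mf(t)=|f(t)|+\sup_{\ell\ge1}\frac1\ell\int_{t-\ell}^t|f|.
\]
This operator is bounded on $L^a$ for $a>1$, and on $L^2(\jt^{2s}dt)$ for $0\le s<\frac12$. It preserves the bound $|f|\ls\jt^{-a}$ for $0\le a<1$. It dominates convolution with $\jt^{-a}1_{t>0}$ for $a>1$.

\subsection{Linear Estimates}
We use three known results.
\begin{itemize}
\item[(L1)] \cite{Ya} The operators $W$ and $W^*$ are bounded on $L^a$ for $1\le a\le\infty$, and $f(B)P_c=Wf(B_0)W^*$. In particular $\widetilde f$ is continuous for $f\in L^1$.
\item[(L2)] \cite{Br,NS} For $2\le a<\infty$,
\[
\|e^{itB_0}f\|_a\ls|t|^{-3(\frac12-\frac1a)}\|f\|_{W^{5(\frac12-\frac1a),a'}},\qquad\|e^{itB_0}f\|_{L^3_tL^6_x}\ls\|f\|_{H^{2/3}} .
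\]
Also $\|B_0^{-5}e^{itB_0}\|_{L^1\to L^\infty}\ls\jt^{-3/2}$.
\item[(L3)] \cite{KK} $\|\jx^{-3}e^{tA}P_c\bv\|_\cH\ls\jt^{-3/2}\|\jx^3\bv\|_\cH$.
\end{itemize}
The next lemma is proved in Appendix \ref{AppA}.

\begin{lemma}\label{lin}
Let $0\le s\le\frac13$. Suppose $\dot\bv=A\bv+P_c[\mathbf Q_1+(0,Q_2)]$ and $\bv(0)=P_c\bv_0$. Put $f_1=\|\mathbf Q_1\|_+$, $f_2=\|Q_2\|_2$ and $f_3=\|Q_2\|_{W^{1,6/5}}$. Then
\begin{align*}
[\bv]_s&:=\|\bv\|_{L^\infty_t\cH}+\big\|\jt^s|\bv|_-\big\|_{L^2_t}+\big\|\jt^{3s/5}|\bv|_6\big\|_{L^3_t}\\
&\ls\|\bv_0\|_{\cD_s}+\|\jt^sf_1\|_{L^2_t}+\|\jt^sf_2\|_{L^1_t}+\|\jt^{2s/3}f_3\|_{L^{3/2}_t}.
\end{align*}
\end{lemma}

\begin{lemma}\label{drive}
Let $G,G'\in\sS$ and $\by(t)=\int_0^te^{(t-\tau)A}P_c(0,G)f(\tau)\,d\tau$. Then, for $0\le a\le\frac15$,
\[
|\langle G',B^{-1}\sin(tB)P_cG\rangle|\ls\jt^{-3/2},\qquad|\by|_-\ls Mf,\qquad\big\|\jt^a|\by|_6\big\|_{L^3_t}\ls\|\jt^af\|_{L_t^{17/6}} .
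\]
\end{lemma}

\begin{proof}
We have $B_0^2W^*G=W^*B^2G\in L^1\cap L^2$, and likewise for $G'$. So (L1) and (L2) give the first bound. They also show that $e^{tA}P_c(0,G)$ is $O(\jt^{-9/8})$ in $L^8$ and $O(\jt^{-1})$ in $L^6$. The second bound follows because $\jx^{-\sigma}L^8\subset L^2$.

For the third bound, the part $\tau\ge t/2$ is handled by Young's inequality. By H\"older's inequality, the part $\tau\le t/2$ contributes at most $C\jt^{-6/17}\|\jt^af\|_{L^{17/6}_t}$ to $\jt^a|\by|_6$, and $\jt^{-6/17}\in L^3$.
\end{proof}

\begin{lemma}\label{solv}
Let $S\in\sS$ and $\nu\ge0$. If $\nu<m$, then $(B^2-\nu^2)\phi=S$ has a solution in $\sS$, provided $S\perp\psi$ when $\nu=\Omega$. If $\nu>m$, it has one if and only if $I(S,\nu)=0$.
\end{lemma}

\begin{proof}
Off the continuous spectrum, the (reduced) resolvent preserves polynomial weights. Let $\xi^2=\nu^2-m^2>0$. Necessity follows by taking the distorted Fourier transform.

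Conversely, let $\phi=(H-\xi^2\mp i0)^{-1}S$, with the sign for which $\widetilde S=\widehat{S-V\phi}$ on the sphere of radius $\xi$. We use \cite[Theorem 3.2]{Ag}: if $f\in\jx^{-a}L^2$ with $a>\frac12$, and $\widehat f$ vanishes on this sphere, then $(-\Delta-\xi^2\mp i0)^{-1}f\in\jx^{1-a}H^2$. Applying this repeatedly to $f=S-V\phi$ shows that $\phi$ decays faster than any power. It is real because $H$ has no positive eigenvalues.
\end{proof}

\section{Parametrix Construction}

Write $z=re^{i\vartheta}$, and let $D$ be the real derivative in $z$. Put
\[
\omega(r)^2=\Omega^2+\sum_{2l<k}c_lr^{2l},\qquad\bP_0(z)=(2\operatorname{Re}z\,\psi,\,-2\Omega\operatorname{Im}z\,\psi).
\]

\begin{proposition}\label{prof}
For small $z$ there are a $C^2$ map $\bP=(\Phi,\omega\partial_\vartheta\Phi)$ into $H^2\times H^2$ and a $C^1$ vector field $Z=i\omega z+b(z)$ such that
\begin{equation}\label{profeq}
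X(\bP)=D\bP Z+\bR,\qquad\Sigma(\bR,D\bP\zeta)=0\quad\text{for all }\zeta\in\mathbb C.
\end{equation}
Here
\[
\bR=(0,F)+\bR_1,\qquad F=\sum_{|j|\le k}r^ke^{ij\vartheta}G_j,\qquad G_j=G_{-j}\in P_c\sS,
\]
and $G_j=P_cS_{j,k}$ for every $j$ that appears in \eqref{gamma}. Moreover,
\begin{align}
\|D^l(\bP-\bP_0)\|_{H^2}&\ls r^{5/2-l},\qquad\|\jx^\sigma D^l(\bP-\bP_0)\|_{H^2}\ls r^{11/10-l}&&(l\le2),\label{prof1}\\
|D^lb|+\|D^l\bR_1\|_+&\ls r^{p+1/2-l}&&(l\le1).\label{prof2}
\end{align}
\end{proposition}

\begin{proof}
\emph{Cases (R) and (D).} Solve \eqref{rec} for $d<k$. At order $k$, solve only its $\psi$-component. That is, set $\phi_{\pm1,k}=0$ and $\phi_{j,k}=P_dS_{j,k}/((1-j^2)\Omega^2)$ for $|j|\ge3$. Let $G_j=P_cS_{j,k}$ and
\[
\Phi=\sum_{d\le k}\sum_jr^de^{ij\vartheta}\phi_{j,d}.
\]
This is a polynomial in $z,\bar z$ with coefficients in $\sS$, so \eqref{prof1} holds. We have
\begin{equation}\label{res}
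\lambda\Phi^3-\omega^2\partial_\vartheta^2\Phi-B^2\Phi=F+R_0,\qquad\|\jx^\sigma D^lR_0\|_2\ls r^{p+1-l}\quad(l\le1),
\end{equation}
because $R_0$ contains only terms of degree at least $k+2$.

\emph{Case (F).} Now $c_1<0$, so $B^2-n^2\omega^2=H+\nu^2$, where $\nu/r$ is a smooth positive function of $r^2$. Let $S=S_{n,n}\in\sS$ and $f_\nu=(H+\nu^2)^{-1}S$. We claim that, for $l\le2$,
\begin{equation}\label{tail}
\|(\nu\partial_\nu)^l(f_\nu-f_0)\|_\infty\ls\nu,\qquad\|\jx^a(\nu\partial_\nu)^lf_\nu\|_{H^2}\ls\nu^{-1/2-a}\quad(a=0,\sigma).
\end{equation}
The kernel $K_\nu=e^{-\nu|x|}/(4\pi|x|)$ satisfies both bounds, with $L^2$ in place of $H^2$. We have $P_cf_\nu=W(K_\nu*W^*S)$, and $P_df_\nu$ is smooth in $\nu$. So (L1) gives the first bound in \eqref{tail}, and also $f_0\in L^\infty$.

It follows that $\jx^\sigma(\nu\partial_\nu)^l(S-Vf_\nu)$ is bounded in $L^1$, since $\delta>3+\sigma$. The identity $f_\nu=K_\nu*(S-Vf_\nu)$ now gives the second bound in $L^2$. The equation for $f_\nu$ upgrades it to $H^2$. Since $f_0$ and $\Delta f_0$ are bounded, we also have $f_0\sS\subset\sS$.

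Repeat the construction above with two changes. Omit the term $n^2c_1f_0$ from $S_{n,k}$, and replace $r^nf_0$ by $r^nf_\nu$ in $\Phi$. All $S_{j,k}$ then lie in $\sS$, because $f_0$ enters them only through $\psi^2f_0$. The omitted term is accounted for by the exact identity $(B^2-n^2\omega^2)f_\nu=S$. Since $n\ge3$, \eqref{tail} gives \eqref{prof1}.

The remainder $R_0$ is a sum of terms $r^de^{ij\vartheta}$ times one of the following:
\begin{itemize}
\item a multiple of $\psi^2(f_\nu-f_0)$, with $d=k$;
\item an element of $\sS$ times at most two factors $f_\nu$, with $d\ge k+2$;
\item a multiple of $f_\nu^3$, with $d=3n$.
\end{itemize}
As $3n-\frac12-\sigma>k+1$, \eqref{tail} gives \eqref{res} in this case too.

\emph{Orthogonality.} In all cases, \eqref{res} says that $X(\bP)=D\bP[i\omega z]+(0,F+R_0)$. The form $\Sigma(D\bP\,\cdot,D\bP\,\cdot)$ is nondegenerate for small $z$. Define $b$ by
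\[
\Sigma(D\bP b,D\bP\zeta)=-\langle F+R_0,D\Phi\,\zeta\rangle\quad\text{for all }\zeta,
\]
and put $\bR_1=(0,R_0)-D\bP b$. Then \eqref{profeq} holds. Since $F\perp\psi$, \eqref{prof1} and \eqref{res} give $|D^lb|\ls r^{k+3/2-l}+r^{p+1-l}$. This implies \eqref{prof2}.
\end{proof}

\section{An ODE for the Amplitude}

\subsection{Modulation}
By the implicit function theorem we may write
\begin{equation}\label{dec}
\bu=\bP(z)+\be,\qquad\Sigma(\be,D\bP(z)\zeta)=0\quad\text{for all }\zeta,
\end{equation}
with $z\in C^1$ and $r+\|\be\|_\cH\ls\ep$. Let $\eta$ be the first component of $\be$. By \eqref{dec} and \eqref{prof1},
\begin{equation}\label{Pd}
\|P_d\be\|_\cH\ls\min(r^{1/10}|\be|_-,\ \ep r^{3/2}),\qquad\text{hence}\qquad\rho e^{i\theta}=z\,(1+O(r^{1/2})).
\end{equation}
Put $e=\dot z-Z(z)$. Then
\begin{equation}\label{etaeq}
\dot\be=A\be+\bR-D\bP e+(0,Q),\qquad Q=\lambda(\Phi+\eta)^3-\lambda\Phi^3 .
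\end{equation}
Differentiating \eqref{profeq} gives
\[
X'(\bP)D\bP\zeta=D^2\bP[Z,\zeta]+D\bP\,DZ\,\zeta+D\bR\,\zeta .
\]
The operator $X'(\bP)$ is antisymmetric with respect to $\Sigma$. So differentiating the orthogonality condition in time yields
\begin{equation}\label{mod}
\Sigma(D\bP e,D\bP\zeta)=\Sigma(\be,D^2\bP[e,\zeta])-\Sigma(\be,D\bR\,\zeta)-\lambda\langle3\Phi\eta^2+\eta^3,D\Phi\,\zeta\rangle .
\end{equation}
By \eqref{prof1}, the first term on the right can be absorbed, and $\|\jx^\sigma D^l\Phi\|_{L^6\cap L^\infty}\ls r^{1-l}$ for $l\le1$. Therefore
\begin{equation}\label{ebound}
|e|\ls r^{k-1}|\be|_-+r|\be|_-^2+|\be|_-|\be|_6^2 .
\end{equation}

Let $\mathcal E(z)=E(\bP(z))=2\Omega^2r^2(1+O(r))$. By \eqref{profeq}, $D\mathcal E\,\zeta=\Sigma(D\bP Z,D\bP\zeta)$. So $\dot{\mathcal E}=-\Sigma(D\bP e,D\bP Z)$. Take $\zeta=Z$ in \eqref{mod}, and use \eqref{prof2}, \eqref{ebound} and
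\[
|\Sigma(\be,D^2\bP[e,Z])|\ls|e|\min(r^{1/10}|\be|_-,\,r).
\]
We obtain
\begin{equation}\label{Edot}
\dot{\mathcal E}=\langle\eta,\omega\partial_\vartheta F\rangle+O\big(r^{p+1/2}|\be|_-+r^2|\be|_-^2+r|\be|_6^3\big).
\end{equation}

\subsection{Key Resonant Damping Term}
Fix $t_1\ge0$. In this subsection we set $z=0$ and $\fe=0$ before time $t_1$. For $t\ge t_1$ define
\begin{equation}\label{defs}
\begin{gathered}
\by(t)=\int_{t_1}^te^{(t-\tau)A}(0,F(z(\tau)))\,d\tau,\qquad\fe=|\dot z-i\omega z|,\\
\varrho=(M(r^p))^{1/p},\qquad\fm=M\fe+\frac{r(t_1)}{\langle t-t_1\rangle}.
\end{gathered}
\end{equation}
H\"older's inequality gives $M(r^a)\ls\varrho^a$ for $0<a\le p$. In particular $|\by|_-\ls\varrho^k$. Define the radiated power
\[
\mathcal P(r)=\pi\omega r^{2k}\sum_{m/\omega<j\le k}j\sqrt{j^2\omega^2-m^2}\;I(G_j,j\omega).
\]
In case (D), $k^2\omega^2-m^2=k^2c_1r^2+O(r^4)$. In case (F), $n\omega<m$ for small $r>0$. By continuity of $I$, in all cases
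\begin{equation}\label{power}
\mathcal P(r)=4\Omega^2(\gamma+o(1))\,r^{\kappa+2}\qquad(r\to0).
\end{equation}

\begin{lemma}\label{flux}
There is a real $C^1$ function $\Theta(z)$, independent of $t_1$, with $|\Theta|+r|D\Theta|\ls r^{2k}$, such that
\[
\langle y_1,\omega\partial_\vartheta F\rangle=-\mathcal P(r)+\frac d{dt}\Theta(z)+\mathrm{Err},
\]
where
\begin{equation}\label{err}
|\mathrm{Err}|\ls r^k(\varrho^{p+1/4}+\fm)\qquad\text{and}\qquad|\mathrm{Err}|\ls\varrho^{2/25}(\varrho^{2k+1}+\fm^2).
\end{equation}
\end{lemma}

\begin{proof}
Fix $t$. Symbols without an argument are evaluated at $t$. The total variation of $z\exp(-i\int\omega)$ on $[t-\tau,t]$, including the jump at $t_1$, is $O(\jtau\fm)$. So $r$ also varies by $O(\jtau\fm)$ on this interval. If $\jtau\fm\le r$, then $\omega$ varies by $O(r\jtau\fm)$, and hence
\[
|z(t-\tau)-ze^{-i\omega\tau}|\ls\jtau\fm+r\min(1,r\jtau^2\fm).
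\]
If $\jtau\fm>r$, this bound is still true. Indeed, the left side is always at most $r+r(t-\tau)$, which is then $O(\jtau\fm)$.

Let $\Pi_l(z)=r^ke^{il\vartheta}$, $r_\tau=r+r(t-\tau)$ and $\alpha=6/25$. It follows that
\[
|\Pi_l(z(t-\tau))-e^{-il\omega\tau}\Pi_l(z)|\ls\jtau^{2\alpha}\big(r_\tau^{k-2\alpha}\fm^{2\alpha}+r_\tau^{k-1}r^{1+\alpha}\fm^\alpha\big).
\]
Put $K_{jl}(\tau)=\langle G_j,B^{-1}\sin(\tau B)G_l\rangle$ and $\widehat K_{jl}(\nu)=\int_0^\infty K_{jl}(\tau)e^{-i\nu\tau}d\tau$. Since $\frac32-2\alpha>1$, Lemma \ref{drive} gives
\[
\langle y_1,G_j\rangle=\sum_l\int_0^\infty K_{jl}(\tau)\Pi_l(z(t-\tau))\,d\tau=\sum_l\widehat K_{jl}(l\omega)\Pi_l(z)+O(\mathfrak d),
\]
where $\mathfrak d=\varrho^{k-2\alpha}\fm^{2\alpha}+\varrho^{k+\alpha}\fm^\alpha$. Therefore
\begin{equation}\label{sum}
\langle y_1,\omega\partial_\vartheta F\rangle=\sum_{j,l}ij\omega\,\widehat K_{jl}(l\omega)\,r^{2k}e^{i(j+l)\vartheta}+O(r^k\mathfrak d).
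\end{equation}

By the spectral theorem, $\operatorname{Im}\widehat K_{jj}(\nu)=-\frac\pi2\sqrt{\nu^2-m^2}\,I(G_j,\nu)$ for $\nu>m$, and this quantity vanishes for $0<\nu\le m$. So the terms of \eqref{sum} with $j+l=0$ add up to $-\mathcal P(r)$.

For the other terms, set
\[
h_{jl}(r)=\int_0^\infty K_{jl}(\tau)e^{-il\omega(r)\tau-r^3\tau}d\tau,\qquad\Theta=\sum_{j+l\ne0}\frac j{j+l}\,h_{jl}(r)\,r^{2k}e^{i(j+l)\vartheta}.
\]
The decay of $K_{jl}$ gives $|h_{jl}-\widehat K_{jl}(l\omega)|\ls r^{3/2}$ and $|h_{jl}'|\ls r^{-1/2}$. Also $\frac d{dt}\Theta=\omega\partial_\vartheta\Theta+O(r^{2k-1}\fe)$. Thus
\[
|\mathrm{Err}|\ls r^k\mathfrak d+r^{2k+3/2}+r^{2k-1}\fe .
\]
The last two terms obey both bounds in \eqref{err}.

For the first term we use Young's inequality and $k\ge3$. The exponents $\frac{k-2\alpha}{1-2\alpha}$ and $\frac{k+\alpha}{1-\alpha}$ both exceed $k+\frac54$. So $\mathfrak d\ls\varrho^{p+1/4}+\fm$. Similarly,
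\[
\varrho^k\mathfrak d\ls\big(\varrho^{\alpha(2k-1)-1}+\varrho^{\alpha(k+3/2)-1}\big)(\varrho^{2k+1}+\fm^2),
\]
and both exponents in the first factor are at least $2/25$.
\end{proof}

\subsection{The Reduced System}
From now on $t_1=0$ unless stated otherwise. Put
\[
\bw=P_c\be-\by,\qquad w=|\bw|_-,\qquad g=w+\fm+\varrho^{p+1/4}.
\]
By \eqref{Pd},
\begin{equation}\label{etab}
|\be|_-\ls\varrho^k+w,\qquad|\be|_6\ls|\by|_6+|\bw|_6,\qquad\varrho+w\ls\ep .
\end{equation}
Define $q\ge0$ by $2\Omega^2q^2=\mathcal E-\Theta$. Then $q=r(1+O(r))$, and $q$ is Lipschitz in $t$. Since $F\perp\psi$, we have $\langle\eta-y_1,\partial_\vartheta F\rangle=O(r^kw)$. Combining \eqref{Edot}, \eqref{power} and Lemma \ref{flux}, we find for almost every $t$
\begin{equation}\label{ODE}
\big|\dot q+(\gamma+o(1))q^{\kappa+1}\big|\ls q^{k-1}g+q|\be|_-^2+|\be|_6^3 .
\end{equation}
Here $o(1)\to0$ as $q\to0$. On the set $\{q=0\}$ the inequality holds because $\dot q=0$ almost everywhere there.

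Next we put the equation for $\bw$ in the form of Lemma \ref{lin}. Let $\chi\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$, and let $Q_2=Q\,(1-\chi(\eta/\Phi))$. This is a $C^1$ function of $(\Phi,\eta)$, homogeneous of degree three, which vanishes for $|\eta|\le|\Phi|$. Hence
\[
|Q_2|\ls|\eta|^3,\qquad|\nabla Q_2|\ls\eta^2(|\nabla\eta|+|\nabla\Phi|),\qquad|Q-Q_2|\ls\Phi^2|\eta| .
\]
By \eqref{etaeq}, $\bw$ solves the equation of Lemma \ref{lin} with $\bv_0=\be(0)$ and $\mathbf Q_1=\bR_1-D\bP e+(0,Q-Q_2)$. By \eqref{prof2}, \eqref{ebound} and \eqref{etab},
\begin{equation}\label{src}
f_1+\fe\ls\varrho^{p+1/2}+\ep w+\varrho^k|\be|_6^2,\qquad f_2\ls|\be|_6^3,\qquad f_3\ls\ep|\be|_6^2 .
\end{equation}

\section{Bootstrap Argument}

\subsection{Estimates for the Radiation}
\begin{lemma}\label{rad}
Let $0\le s\le\frac13$ and $\|\bu(0)\|_{\cD_s}\le\ep$. Suppose that on $[0,T]$
\begin{equation}\label{hyp}
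\|\jt^s\varrho^{p+1/4}\|_{L^2_t}+\|\jt^{s/5}\varrho^p\|_{L^\infty_t}\ls\ep^c .
\end{equation}
Then, with a possibly smaller $c$,
\begin{equation}\label{concl}
[\bw]_s+\|\jt^s(g+f_1)\|_{L^2_t}+\int_0^T\jt^{9s/5}|\be|_6^3\,dt\ls\ep^c .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y=\|\jt^{3s/5}|\be|_6\|_{L^3_t}$. Since $\frac{17}6k\ge2p+\frac12$ and $\frac{17}6\cdot\frac35s\le2s$, \eqref{hyp} gives $\|\jt^{3s/5}r^k\|_{L^{17/6}_t}\ls\ep^c$. So $Y\ls\ep^c+[\bw]_s$, by Lemma \ref{drive} and \eqref{etab}. Also
\[
\int\jt^{2s}\varrho^{2k}|\be|_6^4\,dt\ls\ep\,\|\jt^{s/5}\varrho^p\|_{L^\infty_t}Y^3 .
\]
By \eqref{prof1}, $\|\be(0)\|_{\cD_s}\ls\ep$. Lemma \ref{lin} and \eqref{src} now give
\[
[\bw]_s\ls\ep^c+\ep[\bw]_s+\ep^cY^{3/2}+Y^3+\ep Y^2 .
\]
The same inequality holds on every shorter interval. A continuity argument yields $[\bw]_s+Y\ls\ep^c$. The bounds for $f_1$ and $g$ follow from \eqref{src} and the weighted bound for $M$.
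\end{proof}

\subsection{Upper Bound for the Amplitude}
\begin{proposition}\label{upper}
Assume \eqref{FGR}. Let $s\in\{0,s_*\}$ and $\|\bu(0)\|_{\cD_s}\le\ep$. Then \eqref{concl} holds with $T=\infty$, and $r^p\in L^2(0,\infty)$. If $s=s_*$, then $r\ls\jt^{-1/\kappa}$.
\end{proposition}

\begin{proof}
Let $s'=0.99\,s$ and
\[
\mathcal B(T)=\sup_{[0,T]}\jt^{2s'}q^{2+\iota}+\int_0^T\jt^{2s'}q^{2p}\,dt .
\]
Assume $\mathcal B(T)\le1$. Then $r^p\ls\jt^{-2s'p/(2+\iota)}$, and this exponent is less than $p/\kappa<1$. So the same bound holds for $\varrho^p$. Therefore
\[
\varrho\ls\min(\ep,\jt^{-2s'/3}),\qquad\|\jt^{s'}\varrho^p\|_{L^2_t}\ls1.
\]
In particular $\varrho^{1/4}\ls\ep^{1/8}\jt^{-s'/12}$. Since $s-s'\le s'/12$, \eqref{hyp} holds, and with it \eqref{concl}.

Multiply \eqref{ODE} by $q^{1+\iota}$. We have $q^{2+\iota}|\be|_-^2\ls\varrho^{2p+1}+w^2\ls g^2$. Applying Young's inequality to $q^pg$, we get
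\begin{equation}\label{lyap}
\frac d{dt}q^{2+\iota}+\gamma q^{2p}\le f:=C(g^2+q|\be|_6^3),\qquad\int_0^T\jt^{2s}f\,dt\ls\ep^c .
\end{equation}
The last bound follows from \eqref{concl}, because $2s-\frac23s'\le\frac95s$. Integrating against $\jt^{2s'}$ gives
\[
\mathcal B(T)\ls\ep^c+s'\int_0^T\jt^{2s'-1}q^{2+\iota}\,dt .
\]
If $s'>0$, we bound a factor $q^c$ by $C\ep^c$ and use H\"older's inequality with $\mathcal B(T)\le1$. The last integral is then at most
\[
C\ep^c\Big(\int_0^\infty\jt^{2s'-2p/(\kappa+c)}dt\Big)^{(\kappa+c)/(2p)}.
\]
This integral converges for small $c$, since $2p/\kappa=1+2s_*$ and $s'<s_*$. So $\mathcal B(T)\ls\ep^c$, and the bootstrap closes for all $T$.

Now let $s=s_*$ and $t\ge1$. On $[t/2,t]$ consider $U(\tau)=q(\tau)^{2+\iota}-\int_{t/2}^\tau f$. By \eqref{lyap}, $U$ is nonincreasing, and $\dot U\le-\gamma U^{1+1/(2s_*)}$ while $U>0$. Hence
\[
q(t)^{2+\iota}\ls t^{-2s_*}+\int_{t/2}^tf\ls t^{-2s_*}.\qedhere
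\]
\end{proof}

\subsection{The Dichotomy}
The next statement allows $\gamma=0$.

\begin{proposition}\label{dich}
Let $s_*\le s\le\frac13$ and $\|\bu(0)\|_{\cD_s}\le\ep$. Suppose $r\le C_*\jt^{-1/\kappa}$ for all $t\ge0$, with $\ep$ small depending on $C_*$. Then either $r^{-\kappa}/t\to\kappa\gamma$ as $t\to\infty$, or
\begin{equation}\label{fast}
\sup_{t\ge0}\jt^{9s/5}r+\int_0^\infty\jt^{9s/5}|\be|_6^3\,dt\ls\ep^c .
\end{equation}
\end{proposition}

\begin{proof}
We have $\varrho\ls\min(\ep,\jt^{-1/\kappa})$. By \eqref{expo}, the bounds \eqref{hyp} and \eqref{concl} hold with the exponent $s_*$. As $2k>\kappa$, we also have $\int_0^\infty|\be|_-^2\,dt\ls1$. Moreover
\[
J(t):=\int_t^\infty|\be|_6^3\ls\ep^c\jt^{-9s_*/5},\qquad\int_0^t(q^p+g)\ls\jt^{(k-2)/\kappa}.
\]
Let $C_0$ be the constant in \eqref{ODE}, and let $C_1$ be a large constant fixed below.

\emph{Case 1: $q(t_0)>C_1J(t_0)$ for some $t_0$.} Put $\tilde q=q-C_0J$. As long as $q>2C_0J$, we have $q/2<\tilde q\le q$, and \eqref{ODE} gives
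\[
\frac d{dt}\tilde q^{\,2-k}\ls q^p+g+|\be|_-^2\,\tilde q^{\,2-k}.
\]
By Gronwall's inequality,
\begin{equation}\label{lower}
q(t)\ge a_0\min\big(q(t_0),\jt^{-1/\kappa}\big),
\end{equation}
with $a_0\in(0,1)$ independent of $\ep$ and $C_1$. Take $C_1=4C_0/a_0$. For small $\ep$, the right side of \eqref{lower} exceeds $4C_0J(t)$. So \eqref{lower} holds for all $t\ge t_0$.

Inserting it in \eqref{ODE}, we find for large $t$
\[
\frac d{dt}q^{-\kappa}=\kappa\gamma+o(1)+O\big(t^{1/2+s_*}g+t|\be|_-^2+t^{1+1/\kappa}|\be|_6^3\big).
\]
Here $t^{s_*}g\in L^2$, while $|\be|_-^2$ and $t^{1/\kappa}|\be|_6^3$ lie in $L^1$. So the error terms integrate to $o(t)$, and $q^{-\kappa}/t\to\kappa\gamma$.

\emph{Case 2: $q\le C_1J$ for all $t$.} Since $\frac95s_*p>\frac9{10}$, we get $\varrho^p\ls\ep^c\jt^{-9/10}$. Thus \eqref{hyp} holds with the exponent $s$. Then \eqref{concl} and $q\le C_1J$ give \eqref{fast}.
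\end{proof}

By \eqref{Pd}, Propositions \ref{upper} and \ref{dich} prove \eqref{unif} and the dichotomy for $\rho$ in Theorem \ref{T2}. The two alternatives exclude each other because $9s/5>1/\kappa$.

In alternative (i), $\dot\vartheta=\Omega+\frac{c_1}{2\Omega}r^2+O(r^4+\fe/r)$ for large $t$. Since $\jt^{1/\kappa}\fe\in L^2$, the error integrates to $o(t^{1/2})$. On the other hand, $\int^tr^2\sim\frac\kappa{\kappa-2}tr^2\gtrsim t^{1/2}$. This proves the formula for $\theta$.

\section{Forward $H^1$ Scattering}

Assume \eqref{FGR} and $\|\bu(0)\|_\cH\le\ep$, and apply Proposition \ref{upper} with $s=0$. Since $r^p\in L^2$ and $\dot z$ is bounded, $r\to0$. So $\bP(z)+P_d\be\to0$ in $\cH$. It remains to treat $\bw$ and $\by$.

\subsection{The term $\bw$}
Apply Lemma \ref{lin} to $\mathbf Q_11_{[t_1,t_2]}$, and use the unitarity of $e^{tA}$ for $Q_2$. This gives
\begin{equation}\label{wtail}
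\|e^{-t_2A}\bw(t_2)-e^{-t_1A}\bw(t_1)\|_\cH\ls\|f_1\|_{L^2(t_1,t_2)}+\|f_2\|_{L^1(t_1,t_2)} .
\end{equation}
By \eqref{concl}, $e^{-tA}\bw(t)$ converges in $\cH$.

\subsection{The term $\by$}
In case (D) we do not know that $r^k\in L^2$, so Lemma \ref{lin} does not apply. Let $\by^{t_1}$ be the wave \eqref{defs} started at time $t_1$, with the corresponding $\varrho$ and $\fm$. Then
\[
\frac d{dt}\frac12\|\by^{t_1}\|_\cH^2=\langle y^{t_1}_2,F\rangle=\frac d{dt}\langle y^{t_1}_1,F\rangle-\langle y^{t_1}_1,\omega\partial_\vartheta F\rangle+O(\varrho^{2k-1}\fe).
\]
The last term obeys the second bound in \eqref{err}. Integrate, using Lemma \ref{flux} and the boundedness of $M$ on $L^2$ and on $L^{(2k+1)/p}$. With $\bar r=\sup_{t\ge t_1}r$, we obtain
\begin{equation}\label{ytail}
\frac12\|e^{-t_2A}\by(t_2)-e^{-t_1A}\by(t_1)\|_\cH^2=\int_{t_1}^{t_2}\mathcal P+O\Big(\bar r^{\,2/25}\Big[\bar r^{\,2}+\int_{t_1}^{t_2}(r^{2k+1}+\fe^2)\Big]\Big).
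\end{equation}
We have $r^{2k+1}\ls\mathcal P$ by \eqref{power}, and $\fe\in L^2$. Also $\by=P_c\be-\bw$ is bounded in $\cH$. Taking $t_1=0$ in \eqref{ytail} therefore gives $\int_0^\infty\mathcal P<\infty$. Then \eqref{ytail} shows that $e^{-tA}\by(t)$ is Cauchy. This proves Theorem \ref{T1}.

\subsection{The rate of scattering}
Suppose alternative (i) of Theorem \ref{T2} holds. Take $t_1=t$ and $t_2\to\infty$, and use \eqref{concl} with the exponent $s_*\ge1/\kappa$. The right side of \eqref{wtail} is $o(r(t))$, and the error in \eqref{ytail} is $o(r(t)^2)$. By \eqref{power}, $\int_t^\infty\mathcal P\sim2\Omega^2r(t)^2$. Since $\|P_c\bP\|_\cH\ls r^{5/2}$, we conclude that
\[
\|P_c\bu(t)-e^{tA}\bu_+\|_\cH^2\sim4\Omega^2\rho(t)^2 .
\]
Adding $\|P_d\bu\|_\cH^2=4\Omega^2\rho^2$ completes the proof of Theorem \ref{T2}.

\section{Exceptional Data and Sharpness}

\begin{proof}[Proof of Theorem \ref{T3}]
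Given a small $\mathbf f\in P_c\cD_{1/3}$, consider
\begin{equation}\label{fix}
\bu(t)=e^{tA}\mathbf f+\int_0^te^{(t-\tau)A}P_c(0,\lambda u^3)\,d\tau-\int_t^\infty e^{(t-\tau)A}P_d(0,\lambda u^3)\,d\tau .
\end{equation}
We work in the space $\mathcal Z$ of continuous $\cH$-valued functions with norm
\[
\|\bu\|_{\mathcal Z}=\|\bu\|_{L^\infty_t\cH}+\big\|\jt^{1/5}|\bu|_6\big\|_{L^3_t}.
\]
By H\"older's inequality,
\[
\|\jt^{3/5}uu'u''\|_{L^1_tL^2_x}+\|\jt^{2/5}uu'u''\|_{L^{3/2}_tW_x^{1,6/5}}\ls\|\bu\|_{\mathcal Z}\|\bu'\|_{\mathcal Z}\|\bu''\|_{\mathcal Z}.
\]
So the last integral in \eqref{fix} is $O(\jt^{-3/5}\|\bu\|_{\mathcal Z}^3)$ in $\cH$. Together with Lemma \ref{lin} for $s=\frac13$, this shows that the right side of \eqref{fix} is a bounded linear map of $\mathbf f$ plus a bounded cubic map of $\bu$. Hence \eqref{fix} has a unique solution in a fixed small ball of $\mathcal Z$, and it is analytic in $\mathbf f$.

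Set $h(\mathbf f)=P_d\bu(0)=O(\|\mathbf f\|^3)$. This solution solves \eqref{eq} and has $\rho\ls\jt^{-3/5}$, so it is of type (ii). Conversely, a solution of type (ii) satisfies \eqref{fast} with $s=\frac13$. So it is small in $\mathcal Z$, and $P_d\bu\to0$. It therefore solves \eqref{fix} with $\mathbf f=P_c\bu(0)$.
\end{proof}

\begin{remark}\label{counter}
Take $\mathbf f=(\ep f,0)$ with $f\in C_c^\infty$, $f\perp\psi$ and $\langle f^3,\psi\rangle\ne0$. For the solution of \eqref{fix},
\[
(\partial_t^2+\Omega^2)\langle u,\psi\rangle=\lambda\langle u^3,\psi\rangle\ne0\quad\text{at }t=0.
\]
So $\langle u(t_0),\psi\rangle\neq0$ for some $t_0\in[0,1]$. Weighted $H^2\times H^1$ norms propagate over bounded times, so $\bu(t_0)$ is small in $\mathcal W$. Yet this solution has $\rho\ls\jt^{-3/5}$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{T4}{\rm(a)} and {\rm(b)}]
(a) Fix $f\in C_c^\infty$ with $\langle f,\psi\rangle\ne0$. Let $v$ solve \eqref{eq} with data $(\ep T^{-s}f,0)$, and put $u(t)=v(T-t)$. Energy conservation and finite speed of propagation give $\|\jx^s\bu(0)\|_\cH\ls\ep$. But $\rho(T)\approx\ep T^{-s}$, which contradicts \eqref{unif} as $T\to\infty$.

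(b) Suppose $\gamma=0$ and \eqref{unif} holds near $0$ in $\cD_{1/3}$. The first alternative of Proposition \ref{dich} gives $r^{-\kappa}=o(t)$, which contradicts \eqref{unif}. So every small solution satisfies \eqref{fast} with $s=\frac13$. The proof of Theorem \ref{T3} did not use $\gamma>0$. It shows that all small data lie on the graph of $h$, which is impossible.

If there is no obstruction at any order, apply this argument with a finite $k$ so large that $1/\kappa<a$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lin}}\label{AppA}

Steps 1--4 prove the estimate for the free flow $e^{-itB_0}$. Step 5 restores the potential. Let $I_j=[2^j-1,2^{j+1}-1]$.

\emph{Step 1: local estimates.} We claim that, for $0\le s\le\frac13$,
\begin{equation}\label{loc}
\|\jx^{-\sigma}e^{-itB_0}\jx^{-\sigma}\|_{L^2\to L^2}\ls\jt^{-9/8},\qquad\|\jt^s\jx^{-\sigma}e^{-itB_0}f\|_{L^2_{t,x}}\ls\|\jx^sf\|_2 .
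\end{equation}
Decompose frequency space smoothly into dyadic shells $|\xi|\approx\nu<1$ and the region $|\xi|\gtrsim1$, which we label $\nu=1$. Let $\mathcal T=e^{-itB_0}a(-i\nabla)$, where $a$ is supported in the $\nu$-th region and $|\partial^\alpha a|\ls\nu^{-|\alpha|}$. On this region $|\nabla B_0(\xi)|\approx\nu$. Integration by parts in $\xi$ gives
\begin{equation}\label{comm}
t\,\mathcal T=\nu^{-1}\sum_j(x_j\mathcal T_j-\mathcal T_jx_j)+\nu^{-2}\mathcal T',
\end{equation}
with $\mathcal T_j$ and $\mathcal T'$ of the same type as $\mathcal T$.

For $\nu=1$, two uses of \eqref{comm} and interpolation give $\|\jx^{-\sigma}\mathcal T\jx^{-\sigma}\|\ls\jt^{-\sigma}$. For bounded frequencies we use (L2) with exponent $8$. This proves the first bound in \eqref{loc}.

Let $\widehat{f_\nu}$ be the restriction of $\widehat f$ to the $\nu$-th region. For $R\ge1$ and $G\in L^2(|\xi|=\ell)$,
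\[
\int_{|x|\le R}\Big|\int_{|\xi|=\ell}e^{ix\cdot\xi}G\,dS\Big|^2dx\ls\min(R,R^3\ell^2)\int_{|\xi|=\ell}|G|^2dS .
\]
The first bound is the trace estimate of \cite{AH}, and the second is Cauchy--Schwarz. Plancherel's theorem in $t$ then gives
\[
\|1_{|x|\le R}\mathcal Tf\|_{L^2_{t,x}}^2\ls\nu^{-1}R\min(1,\nu R)^2\|f_\nu\|_2^2 .
\]
Summing over dyadic $R$, we get
\begin{equation}\label{smooth}
\|\jx^{-b}\mathcal Tf\|_{L^2_{t,x}}\ls\nu^{\min(b,3/2)-1}\|f_\nu\|_2\qquad(b>\tfrac12,\ b\ne\tfrac32).
\end{equation}
Hardy's inequality in $\xi$ gives $\|f_\nu\|_2\ls\nu\|\jx f\|_2$. So \eqref{comm} and \eqref{smooth} yield
\[
\|\jt\jx^{-8/5}\mathcal Tf\|_{L^2_{t,x}}\ls\nu^{-1/2}\|\jx f\|_2 .
\]
Interpolating with the case $b=13/10$ of \eqref{smooth} gives
\[
\|\jt^{1/3}\jx^{-\sigma}\mathcal Tf\|_{L^2_{t,x}}\ls\nu^{1/30}\|\jx^{1/3}f\|_2 .
\]
This is summable in $\nu$, and so is \eqref{smooth} with $b=\sigma$. We obtain the second bound in \eqref{loc} for $s=\frac13$ and $s=0$. The other values follow by interpolation.

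\emph{Step 2: the data.} Data in $\mathcal W$ give $|\bv(t)|_6\ls\jt^{-1}$ by (L2), which suffices. For data in $\jx^{-s}\cH$, only the $L^3_t$ norm with $s>0$ remains. Splitting at frequency $\Lambda\ge1$ and using (L2), we have
\begin{equation}\label{split}
\|e^{-itB_0}f\|_{L^3(I_j)L^6}\ls\Lambda^{2/3}2^{-2j/3}\|f\|_{W^{1,6/5}}+\Lambda^{-1/3}\|f\|_{H^1}.
\end{equation}
If $f$ is supported in $|x|\le R$, the left side is thus $\ls\min(1,R^{1/3}2^{-2j/9})\|f\|_{H^1}$. Summing over dyadic shells gives the bound $(1+j)2^{-2sj/3}\|\jx^sf\|_{H^1}$ for general $f$. This suffices, since $\frac23s>\frac35s$.

\emph{Step 3: the source $\mathbf Q_1$.} By \eqref{loc}, $|\bv|_-\ls Mf_1$. The dual of \eqref{loc} with $s=0$ gives $\|\bv\|_{L^\infty_t\cH}\ls\|f_1\|_{L^2_t}$. Together with (L2) and the Christ--Kiselev lemma \cite{CK}, it also gives $\||\bv|_6\|_{L^3_t}\ls\|f_1\|_{L^2_t}$.

Now restrict the source to $I_i$, and let $j\ge i+2$. Since $\jx^{-\sigma}H^1\subset W^{1,6/5}$, the splitting used for \eqref{split} gives
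\[
\big\||\bv|_6\big\|_{L^3(I_j)}\ls\big(\Lambda^{2/3}2^{-2j/3}2^{i/2}+\Lambda^{-1/3}\big)\|f_1\|_{L^2(I_i)} .
\]
With $\Lambda=2^{2j/3-i/2}$, the factor in parentheses is $O(2^{-2(j-i)/9})$. As $\frac35s<\frac29$, summation in $i$ and $j$ gives the weighted bound.

\emph{Step 4: the source $Q_2$.} The energy bound is immediate. For $t\in I_j$, the part of the source in $I_{j-1}\cup I_j$ is controlled by $\|\jt^sf_2\|_{L^1_t}$, using Minkowski's inequality and the unweighted homogeneous estimates. By (L2), the earlier part contributes to $|\bv(t)|_6$ at most
\[
C\jt^{-1}\int_0^tf_3\ls\jt^{-2(1+s)/3}\|\jt^{2s/3}f_3\|_{L^{3/2}_t}.
\]
This has finite norm in both weighted spaces.

\emph{Step 5: the potential.} The projection $P_c$ is bounded on all the data and source spaces. Let $\bv^0$ solve the free equation with the same data and source as $\bv$. Then
\[
\bv=P_c\bv^0-\int_0^te^{(t-\tau)A}P_c(0,Vv_1^0)\,d\tau .
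\]
Since $\delta>3+\sigma$, (L3) gives $\|\jx^\sigma Vv_1\|_2\ls\|\jx^{-3}v_1\|_2\ls M(|\bv^0|_-)$. So $\bv$ solves the free equation with the additional source $(0,-Vv_1)$. This source is of type $\mathbf Q_1$ and is controlled by $[\bv^0]_s$. A second use of the free estimate completes the proof. \qed

\section{Proof of Theorem \ref{T4}(c)}

In case (R), let $k$ be the least odd integer with $k\Omega>m$. Let $-\mu^2$ be the eigenvalue of $H_\beta=-\Delta+\beta V$. By \eqref{rec}, the functions $U_j=\phi_{j,j}$ satisfy the closed recursion
\[
S_{j,j}=\lambda\sum_{j_1+j_2+j_3=j}U_{j_1}U_{j_2}U_{j_3},\qquad U_j=(H_\beta+\zeta_j^2)^{-1}S_{j,j}\quad(3\le j\le k-2).
\]
Here all indices are positive, and $\zeta_j=\sqrt{m^2-j^2\Omega^2}$. The ratios $\zeta_j/\mu\in[0,1)$ do not depend on $\beta$.

Fix $\mathbf n\in S^2$ and let $\xi=\sqrt{k^2\Omega^2-m^2}\,\mathbf n$. The potential has compact support, and all the $S_{j,j}$ decay exponentially, locally uniformly in $\beta$. So $\widetilde S_{k,k}(\xi)$ is real analytic in $\beta\in(\beta_0,\beta_1)$. It suffices to show that it is nonzero as $\beta\downarrow\beta_0$, that is, as $\mu\downarrow0$.

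Let $R(\zeta)$ be convolution with $e^{-\zeta|x|}/(4\pi|x|)$, and let $\mathcal O$ be a ball containing $\operatorname{supp}V$. The operator $1+\beta R(\zeta)V$ on $L^2(\mathcal O)$ is analytic in $(\beta,\zeta)$. At $(\beta_0,0)$ its kernel is spanned by the positive zero-energy solution $\varphi=-\beta_0R(0)V\varphi$; see \cite{KS}. The kernel of its adjoint is spanned by $V\varphi$. We have
\[
\langle V\varphi,\varphi\rangle=-\|\nabla\varphi\|_2^2/\beta_0\ne0.
\]
Also $\int V\varphi\ne0$, because a positive harmonic function outside a ball cannot be $o(1/|x|)$. So the eigenvalue $0$ is algebraically simple, and its $\zeta$-derivative is a nonzero multiple of $(\int V\varphi)^2$. The perturbed eigenvalue vanishes at $\zeta=\mu$. Hence, as $\beta\downarrow\beta_0$ and $\zeta\to0$,
\begin{equation}\label{pole}
(\zeta-\mu)(1+\beta R(\zeta)V)^{-1}\to a_1\,\varphi\,\langle V\varphi,\cdot\rangle,\qquad a_1\in\R\setminus\{0\}.
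\end{equation}

Suppose that
\begin{equation}\label{Scond}
S\to\varphi^3\ \text{in }L^{4/3},\qquad\|S\|_1\ls\mu^{-1/4}.
\end{equation}
Let $\zeta/\mu\ne1$ be a constant with $\operatorname{Re}\zeta\ge0$, and let $v$ solve $v=R(\zeta)(S-\beta Vv)$. Then \eqref{pole} gives
\begin{equation}\label{vlim}
(\zeta-\mu)v\to a_2\varphi\ \text{in }L^2(\mathcal O),\qquad a_2=-a_1\|\varphi\|_4^4/\beta_0\ne0 .
\end{equation}
For $\zeta\ge0$, the kernel of $R(\zeta)$ converges to that of $R(0)$ in $L^2+L^4$. So the equation for $v$ shows that \eqref{vlim} holds in $L^4(\R^3)$. For $\zeta>0$ the kernel has $L^{8/3}$ norm $O(\mu^{-1/8})$, so $\|(\zeta-\mu)v\|_{8/3}\ls\mu^{-1/8}$.

In the same way, a suitable multiple $u_1$ of $\psi$ satisfies $u_1\to\varphi$ in $L^4$ and $\|u_1\|_{8/3}\ls\mu^{-1/8}$. Replacing $\psi$ by $u_1$ multiplies $S_{k,k}$ by a nonzero number. We now claim, by induction, that
\[
U_j=(-\lambda a_2/\mu)^{(j-1)/2}\,b_j\,u_j,
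\]
where $b_j>0$ is constant, $u_j\to\varphi$ in $L^4$, and $\|u_j\|_{8/3}\ls\mu^{-1/8}$ if $\zeta_j>0$.

Indeed, all terms of $S_{j,j}$ carry the same power of $-\lambda a_2/\mu$. So $S_{j,j}$ is a nonzero multiple of a convex combination $S$ of products $u_{j_1}u_{j_2}u_{j_3}$. At most one factor in each product has $\zeta_{j_i}=0$. Thus \eqref{Scond} follows from H\"older's inequality with exponents $4,\frac83,\frac83$. Since $\zeta_j-\mu<0$, \eqref{vlim} gives the claim for $j$.

Finally, apply \eqref{vlim} for $j=k$ and $\zeta=\pm i|\xi|$, with the sign for which $\widetilde S(\xi)=\widehat{S-\beta Vv}(\xi)$. Since $\mu\|S\|_1\to0$,
\[
(\zeta-\mu)\widetilde S(\xi)\to-(2\pi)^{-3/2}\beta_0a_2\int V\varphi\neq0 .
\]
So $\widetilde S_{k,k}(\xi)$ has only isolated zeros in $(\beta_0,\beta_1)$, and $\gamma>0$ elsewhere. \qed

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, \emph{Ann. Scuola Norm. Sup. Pisa} \textbf{2} (1975), 151--218.

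\bibitem{AH} S. Agmon, L. H\"ormander, Asymptotic properties of solutions of differential equations with simple characteristics, \emph{J. Analyse Math.} \textbf{30} (1976), 1--38.

\bibitem{AS} X. An, A. Soffer, Fermi's golden rule and $H^1$ scattering for nonlinear Klein--Gordon equations with metastable states, arXiv:1510.06485.

\bibitem{BC} D. Bambusi, S. Cuccagna, On dispersion of small energy solutions to the nonlinear Klein--Gordon equation with a potential, \emph{Amer. J. Math.} \textbf{133} (2011), 1421--1468.

\bibitem{Br} P. Brenner, On scattering and everywhere defined scattering operators for nonlinear Klein--Gordon equations, \emph{J. Differential Equations} \textbf{56} (1985), 310--344.

\bibitem{CDKP} G. Chen, G. Y. Diebou, A. Kairzhan, F. Pusateri, Global dynamics for the 1D quartic Klein--Gordon equation with an internal mode, arXiv:2610.06456.

\bibitem{CK} M. Christ, A. Kiselev, Maximal functions associated to filtrations, \emph{J. Funct. Anal.} \textbf{179} (2001), 409--425.

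\bibitem{CJN} H. D. Cornean, A. Jensen, G. Nenciu, Metastable states when the Fermi golden rule constant vanishes, arXiv:1311.7502.

\bibitem{CM} S. Cuccagna, M. Maeda, Coordinates at small energy and refined profiles for the nonlinear Schr\"odinger equation, \emph{Ann. PDE} \textbf{7} (2021).

\bibitem{CMS} S. Cuccagna, M. Maeda, S. Scrobogna, Small energy stabilization for 1D nonlinear Klein Gordon equations, arXiv:2206.08012.

\bibitem{Fa} K. Fan, Resonance, energy transfer and radiation damping for cubic Klein--Gordon equations in 2D, arXiv:2612.10423.

\bibitem{Ga} Z. Gang, Perturbation expansion and $N$-th order Fermi golden rule of the nonlinear Schr\"odinger equations, arXiv:math/0610381.

\bibitem{JN} A. Jensen, G. Nenciu, The Fermi golden rule and its form at thresholds in odd dimensions, \emph{Comm. Math. Phys.} \textbf{261} (2006), 693--727.

\bibitem{KS} M. Klaus, B. Simon, Coupling constant thresholds in nonrelativistic quantum mechanics. I, \emph{Ann. Physics} \textbf{130} (1980), 251--281.

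\bibitem{KK} A. Komech, E. Kopylova, Weighted energy decay for 3D Klein--Gordon equation, \emph{J. Differential Equations} \textbf{248} (2010), 501--520.

\bibitem{LP} T. L\'eger, F. Pusateri, Internal modes and radiation damping for quadratic Klein--Gordon in 3D, arXiv:2112.13163.

\bibitem{LLY} Z. Lei, J. Liu, Z. Yang, Energy transfer, weak resonance, and Fermi's golden rule in Hamiltonian nonlinear Klein--Gordon equations, arXiv:2201.06490.

\bibitem{LLY2} Z. Lei, J. Liu, Z. Yang, Energy transfer and radiation in Hamiltonian nonlinear Klein--Gordon equations: general case, arXiv:2307.16191.

\bibitem{NS} K. Nakanishi, W. Schlag, \emph{Invariant Manifolds and Dispersive Hamiltonian Evolution Equations}, European Mathematical Society, 2011.

\bibitem{Si} I. M. Sigal, Nonlinear wave and Schr\"odinger equations. I. Instability of periodic and quasiperiodic solutions, \emph{Comm. Math. Phys.} \textbf{153} (1993), 297--320.

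\bibitem{SW} A. Soffer, M. I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, \emph{Invent. Math.} \textbf{136} (1999), 9--74.

\bibitem{TY} T.-P. Tsai, H.-T. Yau, Classification of asymptotic profiles for nonlinear Schr\"odinger equations with small initial data, \emph{Adv. Theor. Math. Phys.} \textbf{6} (2002), 107--139.

\bibitem{Ya} K. Yajima, The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators, \emph{J. Math. Soc. Japan} \textbf{47} (1995), 551--581.

\end{thebibliography}
\end{document}
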